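\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Pf}{Pf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Log Symplectic Compactifications]
{Log Symplectic Compactifications and the Curious Hard Lefschetz Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an orbifold log symplectic compactification of any affine
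orbifold of log Kodaira dimension zero which carries a logarithmic
symplectic form. We deduce the curious hard Lefschetz theorem for the generic
character varieties of every connected complex reductive group, and for all
smooth cluster varieties of full rank and even dimension.
\end{abstract}
\maketitle

Counting points over finite fields led Hausel and Rodriguez-Villegas
\cite{Hau-Rod} to an unexpected symmetry in the cohomology of character
varieties. These varieties are affine, so the usual hard Lefschetz theorem
fails for them. Nevertheless, for a twisted $GL_r$-character variety $U$ of
dimension $2n$, they conjectured that a class $\sigma$ of degree two and weight
four gives isomorphisms
\begin{equation} \label{eqn:CHL}
\sigma^p: \Gr^W_{2n-2p}H^k(U, \bC) \stackrel{\cong}{\longrightarrow}
\Gr^W_{2n+2p}H^{k+2p}(U, \bC), \qquad p, k \geq 0.
\end{equation}
This is called the {\em curious hard Lefschetz property}. It was the
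motivation for the $P=W$ conjecture of de Cataldo-Hausel-Migliorini
\cite{deC-Hau-Mig}, which would identify (\ref{eqn:CHL}) with the relative hard
Lefschetz theorem for the Hitchin map. One therefore expects (\ref{eqn:CHL})
for every reductive group.

The case $r=2$ was settled in \cite{Hau-Rod}. Mellit \cite{Mel} used cell
decompositions to prove (\ref{eqn:CHL}) for $GL_r$, allowing punctures with
generic monodromy. Later, Maulik-Shen \cite{Mau-She} and
Hausel-Mellit-Minets-Schiffmann \cite{Hau-Mel-Min-Sch} proved $P=W$ for
$GL_r$. By de Cataldo-Maulik-Shen \cite{deC-Mau-She}, this also gives the case
of $SL_r$ with $r$ prime. These proofs of $P=W$ rely on the generation of
cohomology by tautological classes, which fails for general groups. As far as
we know, (\ref{eqn:CHL}) has remained open for a general reductive group.
In another direction, Lam-Speyer \cite{Lam-Spe} proved it for the
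even-dimensional cluster varieties of full rank which satisfy a combinatorial
condition, the Louise property.

On a symplectic manifold, the natural partner of the Lefschetz operator is the
contraction $\Lambda$ with the Poisson bivector. It does not act on de Rham
cohomology in general, because its commutator with $d$ is the
Batalin-Vilkovisky operator of Koszul \cite{Kos}. For a K\"{a}hler form,
Cao-Zhou \cite{Cao-Zho} split this operator by type and placed the resulting
algebra on the Dolbeault complex, where Hodge theory controls it. A similar passage
to the Dolbeault complex works with a holomorphic symplectic form in the role of the K\"{a}hler
form. The Lefschetz theorem so obtained is due to Fujiki \cite{Fuj} in the
compact case. Harder \cite{Har} extended it to open varieties, and deduced
(\ref{eqn:CHL}) when $\sigma$ has type $(2,2)$. He assumed that there is a smooth
normal crossing compactification on which $\sigma$ is nondegenerate as a
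logarithmic form. This is exactly what makes $\Lambda$ preserve logarithmic
forms. However, such compactifications were not known for character varieties
in general. Even the weaker log Calabi-Yau property was a conjecture outside
special cases, see Whang \cite{Wha} and Mauri-Mazzon-Stevenson
\cite{Mau-Maz-Ste}.

In this paper, we show that the missing compactification exists as an
orbifold, whenever $U$ is affine of log Kodaira dimension zero and $\sigma$ has
logarithmic poles (Theorem \ref{thm:compactification}). It is a minimal model.
The main point is that the Poisson bivector turns the residues of $\sigma$ into
vector fields transverse to the boundary. Up to finite covers, the boundary then
has no singularities other than those of the interior. We verify the hypotheses
for character varieties, and obtain (\ref{eqn:CHL}) for all connected reductive
groups, all genera and all generic semisimple monodromies (Theorem
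\ref{thm:character}). We also remove the Louise property from the theorem of
Lam-Speyer (Theorem \ref{thm:cluster}). Singularities worse than finite
quotients are not treated, and we do not prove $P=W$.

\section{Lefschetz operators on logarithmic Dolbeault cohomology}

This section collects the Hodge theory that we need. Apart from the passage to
orbifolds, the result and its proof are those of Harder \cite{Har}.
All varieties are over $\bC$, and cohomology has complex coefficients unless
others are indicated.

By a {\em symplectic orbifold} we mean an irreducible normal quasi-projective
variety $U$ of dimension $2n$ with quotient singularities, together with a closed
nondegenerate algebraic $2$-form $\sigma$ on its smooth locus.
A {\em log symplectic compactification} is a normal projective variety
$Y$ containing $U$ as a dense open set, with the following property. Put
$D = Y \setminus U$. Every point of $Y$ has an analytic neighborhood
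$B/\Gamma$, where $B$ is a ball and $\Gamma$ is a finite group acting freely in
codimension one, such that
\begin{itemize}
\item the preimage $D_B$ of $D$ is a normal crossing divisor in $B$;
\item $\sigma$ pulls back to a nowhere degenerate section of
$\Omega^2_B(\log D_B)$.
\end{itemize}

Given such a pair, let $\Omega^p_Y(\log D)$ be the sheaf of invariant
logarithmic $p$-forms in these charts, and let
$(\cA^{p,*}, \bar{\partial})$ be its orbifold Dolbeault complex.
By Steenbrink \cite{Ste}, $\S 1$, the complex $\Omega^*_Y(\log D)$ with its
filtration by degree computes $H^*(U)$ with its Hodge filtration $F$, and the
spectral sequence degenerates at $E_1$. Thus
\begin{equation} \label{eqn:Hodge}
H^q(\cA^{p,*}, \bar{\partial}) = H^q(Y, \Omega^p_Y(\log D))
\cong \Gr_F^p H^{p+q}(U).
\end{equation}
In particular, $\sigma$ defines a class $[\sigma] \in F^2H^2(U)$.

Let $L = \sigma \wedge \cdot$, and let $\Lambda$ be the contraction with
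$\sigma^{-1}$. In each chart, $\sigma^{-1}$ is a holomorphic section of
$\wedge^2 T_B(-\log D_B)$. Hence both operators act on $\cA^{*,*}$, and with the
usual choice of sign,
\begin{equation} \label{eqn:sl2}
[L, \bar{\partial}] = [\Lambda, \bar{\partial}] = 0, \qquad
[L, \Lambda] = p-n \ \text{ on } \cA^{p,q}.
\end{equation}
Koszul's operator $\Delta = [\Lambda, \partial]$ makes
$(\cA^{*,*}, \wedge, \bar{\partial}, \Delta)$ a logarithmic counterpart of the
algebra in \cite{Cao-Zho}. The operator $\Delta$ is the only obstacle to an
action of $\Lambda$ on de Rham cohomology. By (\ref{eqn:Hodge}), this obstacle
disappears on $\Gr_F H^*(U)$.

We also use Deligne's splitting $H^k(U) = \oplus_{a,b} I^{a,b}H^k(U)$, see
Peters-Steenbrink \cite{Pet-Ste}, $\S 3.1$. It satisfies
$$F^p = \oplus_{a \geq p} I^{a,b}, \qquad W_m = \oplus_{a+b \leq m} I^{a,b},
\qquad \dim I^{a,b} = \dim I^{b,a},$$
and it is compatible with pullbacks and cup products. The cohomology is
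{\em Hodge-Tate} if $I^{a,b} = 0$ for $a \neq b$.

\begin{theorem} \label{thm:Lefschetz}
Let $(U, \sigma)$ be a symplectic orbifold which has a log symplectic
compactification. Then for all $p, k \geq 0$, the map
\begin{equation} \label{eqn:FHL}
[\sigma]^p: \Gr_F^{n-p}H^k(U) \rightarrow \Gr_F^{n+p}H^{k+2p}(U)
\end{equation}
is an isomorphism. If moreover $[\sigma] \in I^{2,2}$, then $H^*(U)$ is
Hodge-Tate and (\ref{eqn:CHL}) holds.
\end{theorem}

\begin{proof}
Fix $q$. By (\ref{eqn:sl2}), $\oplus_a H^q(\cA^{a,*}, \bar{\partial})$ is a
finite dimensional $\mathfrak{sl}_2$-module, whose $a$-th summand has weight
$a-n$. So $L^p$ maps the summand $a = n-p$ isomorphically onto the summand
$a = n+p$. Since $\sigma$ is closed, $L$ is an endomorphism of the logarithmic
de Rham complex, and it induces the cup product with $[\sigma]$. Now
(\ref{eqn:Hodge}) gives (\ref{eqn:FHL}).

Assume that $[\sigma] \in I^{2,2}$, and let $P$ be the finite set of all $(a,b)$
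with $I^{a,b}H^*(U) \neq 0$. The cup product with $[\sigma]$ has bidegree
$(2,2)$. By (\ref{eqn:FHL}), $P$ is stable under the involution
$$r(a,b) = (2n-a, b+2n-2a).$$
It is also stable under $s(a,b) = (b,a)$. For $e = b-a$, we have
$$(sr)^2(a,b) = (a-2e, b-2e).$$
This translation does not change $e$, so finiteness of $P$ forces $e=0$.
Therefore $\Gr^W_{2a} \cong I^{a,a} \cong \Gr_F^a$, and (\ref{eqn:FHL}) becomes
(\ref{eqn:CHL}).
\end{proof}

\section{Log symplectic structures on minimal models}

Throughout this section, $(U, \sigma)$ is an {\em affine} symplectic orbifold
of dimension $2n > 0$, and $\Omega = \sigma^n$. Quotient singularities are
$\bQ$-factorial and klt. Since $\Omega$ trivializes $K_U$, the singularities of
$U$ are canonical. A {\em divisor of $\bC(U)$} will mean a prime divisor on
some normal variety birational to $U$. Consider the following conditions:
\begin{itemize}
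\item[(L)] $\sigma$ has at most a logarithmic pole at the generic point of every
divisor of $\bC(U)$.
\item[(K)] For every nonconstant $f \in \cO(U)$ and every $m \geq 1$, the form
$f\Omega^{\otimes m}$ has a pole of order greater than $m$ along some divisor of
$\bC(U)$.
\end{itemize}
Under (L), all poles of $\Omega$ are simple, and (K) says that $U$ has log
Kodaira dimension zero.

Our terminology for pairs is that of Koll\'{a}r-Mori \cite{Kol-Mor}.
In particular, a dlt pair is simple normal crossing (snc) outside a closed set
$Z$, and all divisors with center in $Z$ have discrepancy $>-1$.
We quote three results.
\begin{enumerate}
\item[(a)] Let $(X, \Theta)$ be a $\bQ$-factorial klt pair, projective over a
normal quasi-projective variety $T$. Assume that $\Theta$ is big and
$K_X+\Theta$ is pseudo-effective over $T$. Then the minimal model program (MMP)
over $T$ with scaling of an ample divisor terminates, and on the resulting model
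$K+\Theta$ is semiample over $T$ (\cite{BCHM}, Corollaries 1.4.2 and 3.9.2).
If $\Theta' \equiv_T \Theta$ and $(X, \Theta')$ is dlt, this is also an MMP for
$(X, \Theta')$, and that pair stays $\bQ$-factorial and dlt
(\cite{Kol-Mor}, 3.44).
\item[(b)] Let $(X, D)$ be dlt with $D$ reduced. Its log canonical centers are
the irreducible components of the intersections of components of $D$, and they
are normal (\cite{Kol}, Theorem 4.16). An intersection of two such centers is a
union of such centers (\cite{Fujino1}, Theorem 9.1). If all components of $D$
are Cartier, then they are klt (\cite{Kol-Mor}, 5.50 and 5.51).
\item[(c)] A regular differential form on the smooth locus of a klt variety
extends to a regular form on a log resolution (\cite{GKKP}, Theorem 1.4).
\end{enumerate}

The first step uses a known device: the boundary of an affine variety supports
a big semiample divisor, so (a) applies after a perturbation. Compare Fujino
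\cite{Fujino2}.

\begin{lemma} \label{lm:minimal}
Assume (L) and (K). Then there is a projective $\bQ$-factorial dlt pair $(Y,D)$,
with $D$ reduced, such that $U = Y \setminus D$ and $\Div \Omega = -D$.
\end{lemma}

\begin{proof}
Let $\overline{U}$ be the normalization of a projective closure of $U$. It has
an effective ample Cartier divisor $H$ with support
$\overline{U} \setminus U$. Take a projective log resolution
$\mu_1: Y_1 \rightarrow \overline{U}$ of $(\overline{U}, H)$. Let $D_1$ be the
reduced support of $\mu_1^*H$, and let $B_1$ be the sum of the exceptional
divisors which meet $\mu_1^{-1}(U)$. For small rational $\epsilon > 0$, the pair
$(Y_1, D_1 - \epsilon\mu_1^*H + \frac{1}{2}B_1)$ is klt. Since $\mu_1$ is
birational, (a) applies over $\overline{U}$. We get
$\mu_2: Y_2 \rightarrow \overline{U}$ and a $\bQ$-factorial dlt pair
$(Y_2, D_2 + \frac{1}{2}B_2)$, whose log canonical divisor is nef over
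$\overline{U}$.

Over $U$, this divisor is $\Div \Omega + \frac{1}{2}B_2$. Both terms are
effective and exceptional there, because $U$ is canonical. The negativity lemma
(\cite{Kol-Mor}, 3.39) gives $B_2=0$. Thus $\mu_2$ is small over the
$\bQ$-factorial variety $U$, hence an isomorphism over $U$. So
$U = Y_2 \setminus D_2$, and $D_2$ is the support of the big semiample divisor
$A = \mu_2^*H$.

By (L), the divisor $E = \Div \Omega + D_2$ is effective. It is supported on
$D_2$, and $E \sim K_{Y_2} + D_2$. For a general effective $A' \sim_{\bQ} A$ and
small $\epsilon > 0$, the pair $(Y_2, D_2 - \epsilon A + \epsilon A')$ is klt
with big boundary. Apply (a) over a point. We get a $\bQ$-factorial dlt pair
$(Y,D)$ on which $E_Y = \Div \Omega + D$ is semiample.

At each step, the contracted curves meet the transform of $E$ negatively, so
they lie in its support. Hence no step changes $U$, and $U$ is open in $Y$.
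Since $U$ is affine, $Y \setminus U$ has pure codimension one. The MMP creates no
divisors, so $Y \setminus U = D$.

If $E_Y \neq 0$, then some $H^0(Y, mE_Y)$ contains a nonconstant function $f$.
It is regular on $U$, and $f\Omega^{\otimes m}$ is a section of $m(K_Y+D)$.
As $(Y,D)$ is proper and log canonical, this form has a pole of order at most
$m$ along every divisor of $\bC(U)$. This contradicts (K), so $E_Y = 0$.
\end{proof}

A dlt pair can have singularities much worse than quotients. To exclude them,
fix $y \in D$, and let $D_1, \cdots, D_l$ now denote the components of $D$
through $y$. On an affine neighborhood of $y$ which meets no other component,
write $m_iD_i = \Div t_i$. Let $q: Y' \rightarrow Y$ be the normalization of this
neighborhood in the field generated over $\bC(Y)$ by roots $x_i = t_i^{1/m_i}$.
Then $q$ is \'{e}tale in codimension one, and by purity it is \'{e}tale over
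the smooth locus. Put
$$D_i' = q^*D_i = \Div x_i, \qquad D' = D_1' + \cdots + D_l'.$$
These divisors are reduced, and $\Div \Omega = -D'$ on $Y'$. Log discrepancies
are multiplied by ramification indices (\cite{Kol-Mor}, proof of 5.20).
Therefore $(Y', D')$ is dlt, with closed set $q^{-1}(Z)$.

Outside $q^{-1}(Z)$, all $D_i'$ and $D_i' \cap D_j'$ are smooth. No log canonical
center lies in $q^{-1}(Z)$. By (b), two distinct components of $D_i'$, or of
$D_i' \cap D_j'$, are therefore disjoint. Choose $y' \in q^{-1}(y)$, and shrink
$Y'$ around $y'$ so that all $D_i'$ and $D_i' \cap D_j'$ are irreducible.

\begin{proposition} \label{prop:fields}
For each $j$, there is a holomorphic vector field $v_j$ on $Y'$ near $y'$, such
that $v_j(x_j) = 1$ on $D_j'$ and $v_j(x_i) \in (x_i)$ for $i \neq j$.
\end{proposition}

\begin{proof}
Write $S = D_j'$ and $x = x_j$. Let $Y^{\circ}$ be the snc locus of $(Y', D')$.
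By (L), $\sigma$ is a section of $\Omega^2(\log D')$ on $Y^{\circ}$. It is
nondegenerate there, since $\Div \Omega = -D'$.

The divisor $S$ is normal and Cartier, so $S$ and $Y'$ are smooth at the
codimension one points of $S$. Those points which lie on another $D_i'$ are
generic points of log canonical centers. Hence $S \setminus Y^{\circ}$ has
codimension at least two in $S$.

Let $\alpha$ be the residue of $\sigma$ along $S$. It is a closed logarithmic
$1$-form on $S \cap Y^{\circ}$. Its residue along the irreducible divisor
$S \cap D_i'$ is therefore a constant $b_i$, and
$$\alpha_0 = \alpha - \sum_{i \neq j} b_i \dlog x_i|_S$$
is a closed regular $1$-form on the smooth locus of $S$. By (b) and (c), it
extends to a log resolution $\nu: \tilde{S} \rightarrow S$. Klt singularities
are rational, so $R^1\nu_*\cO = 0$. The exponential sequence gives
$R^1\nu_*\bZ = 0$, hence $R^1\nu_*\bC = 0$. Thus $\alpha_0 = dh$ over an analytic
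neighborhood of $y'$ in $S$. By normality, $h$ descends to a holomorphic function
on that neighborhood. Extend it to $Y'$ near $y'$, and put
$$a = dh + \sum_{i \neq j} b_i \dlog x_i.$$
Define a section $e$ of $T(-\log D')$ on $Y^{\circ}$, near $y'$, by
$\iota_e\sigma = a$.

At a general point of $S$, complete $x$ to local coordinates
$(x, z_2, \cdots, z_{2n})$. Express $a$ and $\iota_{x\partial_x}\sigma$ in the
frame $\dlog x, dz_2, \cdots, dz_{2n}$. Along $S$, both have zero as the
coefficient of $\dlog x$, and their other coefficients are those of $\alpha$.
So their difference lies in $x\Omega^1(\log S)$. By nondegeneracy,
$$e - x\partial_x \in xT(-\log S).$$
Hence $v_j = e/x$ is holomorphic at the general points of $S$, and $v_j(x) = 1$
there. On $Y^{\circ} \setminus S$, it is holomorphic and tangent to the other
$D_i'$. Since $Y'$ is normal, $v_j$ extends to a derivation of $\cO_{Y'}$ near
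$y'$. The identities $v_j(x)|_S = 1$ and $v_j(x_i)|_{D_i'} = 0$ persist by
continuity.
\end{proof}

\begin{theorem} \label{thm:compactification}
Every affine symplectic orbifold which satisfies (L) and (K) has a log symplectic
compactification. One can take the pair $(Y,D)$ of Lemma \ref{lm:minimal}.
\end{theorem}

\begin{proof}
At points of $U$, use the orbifold charts of $U$. For $y \in D$, keep the
notation above. Recall that if a vector field $v$ and a function $x$ on a complex
space satisfy $x(y')=0$ and $v(x)(y') \neq 0$, then the flow of $v$ identifies the
germ at $y'$ with $\{x=0\} \times (\bC, 0)$. This is the analytic form of
Zariski's lemma, see Fischer \cite{Fis}, Chapter 2.

Apply it to $v_1$, whose flow preserves $D_2', \cdots, D_l'$. Then apply it to
the restriction of $v_2$ to $D_1'$, and continue in this way. With
$T = D_1' \cap \cdots \cap D_l'$, we obtain an isomorphism of germs
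$$(Y', D') \cong (T \times \bC^l, \ T \times \{s_1 \cdots s_l = 0\}).$$
The germ of $T \times \bC^l$ at $(y', 0)$ is isomorphic to its germ at $(y', s)$.
If $s$ is small and all $s_i \neq 0$, the latter point lies over $U$. A cover of a
quotient singularity which is \'{e}tale in codimension one is again a quotient
singularity. So $T \times \bC^l$ has a quotient singularity at $(y',0)$.

It follows that the smooth locus of the germ $T$ has finite fundamental group.
Let $\tilde{T} \rightarrow T$ be the finite normal cover which extends its
universal cover. Then $\tilde{T} \times \bC^l$ is the uniformizing chart of
$T \times \bC^l$, so $\tilde{T}$ is smooth. The map of germs
$\tilde{T} \times \bC^l \rightarrow (Y,y)$ is finite and \'{e}tale in codimension
one. It is Galois, because a ball minus an analytic set of codimension two is
simply connected. The preimage of $D$ is $\{s_1 \cdots s_l = 0\}$. The pullback
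of $\sigma$ is logarithmic by (L), and nondegenerate since $\Div \Omega = -D$.
\end{proof}

We say that $\sigma$ is of {\em symbol type} if, over some finite extension $K$ of
$\bC(U)$,
$$\sigma = \sum_j c_j \dlog f_j \wedge \dlog g_j, \qquad
c_j \in \bC, \quad f_j, g_j \in K^*.$$
Combining Theorems \ref{thm:Lefschetz} and \ref{thm:compactification}, we obtain

\begin{theorem} \label{thm:main}
Let $(U, \sigma)$ be an affine symplectic orbifold. If $\sigma$ is of symbol type
and (K) holds, then $U$ has a log symplectic compactification, $H^*(U)$ is
Hodge-Tate, and (\ref{eqn:CHL}) holds.
\end{theorem}

\begin{proof}
Let $E$ be a divisor of $\bC(U)$, and $E'$ a divisor of $K$ above it. Each
$\dlog f \wedge \dlog g$ is logarithmic along $E'$. At the generic point,
$\Omega^2(\log E')$ is the pullback of $\Omega^2(\log E)$. So (L) holds, and
Theorem \ref{thm:compactification} applies.

It remains to check that $[\sigma] \in I^{2,2}$. Choose a smooth dense open set
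$U^{\circ} \subset U$ and a finite \'{e}tale cover $V \rightarrow U^{\circ}$ with
function field $K$, on which all $f_j$ and $g_j$ are units. The class of
$\dlog f_j \wedge \dlog g_j$ is pulled back from $(\bC^*)^2$. Hence the image of
$[\sigma]$ lies in $I^{2,2}H^2(V)$. The map $H^2(U^{\circ}) \rightarrow H^2(V)$ is
injective. Since $U$ is a rational homology manifold, the kernel of
$H^2(U) \rightarrow H^2(U^{\circ})$ is spanned by classes of divisors, so it lies
in $I^{1,1}$. Thus $[\sigma] \in I^{2,2} \oplus I^{1,1}$. As
$[\sigma] \in F^2$, its second component vanishes.
\end{proof}

\begin{remark}
Take $\sigma = \dlog x \wedge \dlog y$ on an open subset of $(\bC^*)^2$. The
complement of a point satisfies (K) but is not affine. The complement of
$\{x+y=1\}$ is affine but violates (K). In both cases (\ref{eqn:CHL}) fails.
\end{remark}

\section{Curious hard Lefschetz theorem for character varieties}

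Let $G$ be a connected complex reductive group with Lie algebra $\fg$. Fix a closed
embedding $G \subset SL_N(\bC)$. The trace form is then nondegenerate on $\fg$.
Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $b \geq 1$
boundary circles, and let $C_1, \cdots, C_b \subset G$ be semisimple conjugacy
classes. Set
$$R = \Big\{ (A_i, B_i, X_j) \in G^{2g} \times C_1 \times \cdots \times C_b :
\prod_{i=1}^g [A_i, B_i] \prod_{j=1}^b X_j = 1 \Big\}.$$
The character variety is the affine quotient $R /\!\!/ G$. Closed surfaces, with
or without twisting, correspond to $b=1$ and $C_1$ central.

A connected component $U$ of $R /\!\!/ G$ will be called {\em generic} if every
point of $R$ over $U$ has finite stabilizer modulo the center of $G$. This holds
when the representations over $U$ are all irreducible. Examples are the twisted
character varieties of $GL_r$, $SL_r$ and $PGL_r$ in degree prime to $r$, and the
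character varieties with generic conjugacy classes, see Boalch \cite{Boa}.
From now on, $U$ is generic and of positive dimension.

We recall two standard facts. First, $R$ is smooth over $U$, and by Luna's slice
theorem $U$ has quotient singularities. The tangent space to the slice at a
representation $\rho$ is the image of $H^1(\Sigma, \partial\Sigma; \fg_{\rho})$
in $H^1(\Sigma; \fg_{\rho})$. If $\tilde{z}$ denotes a relative lift of $z$, then
\begin{equation} \label{eqn:Goldman}
\sigma(z, z') = \langle \tr(\tilde{z} \cup z'), [\Sigma, \partial\Sigma] \rangle
\end{equation}
defines an algebraic symplectic form on the slices. See Goldman \cite{Gol},
Guruprasad-Huebschmann-Jeffrey-Weinstein \cite{GHJW}, and \cite{Boa}.
A finite group of symplectic transformations contains no reflections, so
$(U, \sigma)$ is an affine symplectic orbifold.

Second, eliminating $X_b$ embeds $R$ as a closed subvariety of $G^m$, where
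$m = 2g+b-1$. There is a bivector field $\Pi$ on $G^m$, a linear combination with
constant coefficients of wedge products of left and right invariant vector fields
on the factors, with the following property. For $G$-invariant functions $\phi$
and $\psi$, the function $\Pi(d\phi, d\psi)$ is invariant, and it induces on $U$
the Poisson bracket of $\phi|_U$ and $\psi|_U$ defined by $\sigma$. See
Fock-Rosly \cite{Foc-Ros} and Alekseev-Kosmann-Schwarzbach-Meinrenken
\cite{AKM}.

We begin with a general criterion for (K).

\begin{lemma} \label{lm:quadratic}
Let $(U, \sigma)$ be any affine symplectic orbifold. Assume that $\cO(U)$ has
generators $f_1, \cdots, f_M$, with positive integer weights $d_1, \cdots, d_M$,
such that each $\{f_i, f_j\}$ is a polynomial in the generators of weighted degree
at most $d_i+d_j$. Then (K) holds.
\end{lemma}

\begin{proof}
Let $d_0$ be a common multiple of the $d_i$, and put $u_i = f_i^{d_0/d_i}$. The map
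$u: U \rightarrow \bC^M$ is finite. Let $\overline{U}$ be the normalization in
$\bC(U)$ of the closure of $u(U)$ in $\bP^M$. Then $U$ is the preimage of $\bC^M$
in $\overline{U}$. A nonconstant $f \in \cO(U)$ has a pole along some prime divisor
$E \subset \overline{U} \setminus U$. It suffices to show that $\Omega$ also has a
pole along $E$.

Let $w$ be the valuation of $E$. After reordering, we have
$w(u_1) = \min_i w(u_i) = -e < 0$. The divisor $E$ maps finitely to the hyperplane
at infinity. So we may assume that $u_2/u_1, \cdots, u_{2n}/u_1$ restrict to
algebraically independent functions on $E$. Then $w(f_i) \geq -ed_i/d_0$ for all
$i$, with equality for $i \leq 2n$. The hypothesis gives
$$w\left(\frac{\{f_i, f_j\}}{f_if_j}\right) \geq 0, \qquad 1 \leq i, j \leq 2n.$$
The form $\theta = \dlog f_1 \wedge \cdots \wedge \dlog f_{2n}$ is a nonzero
constant multiple of
$$\dlog u_1 \wedge \dlog (u_2/u_1) \wedge \cdots \wedge \dlog (u_{2n}/u_1),$$
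so it has a pole of order exactly one along $E$. On the other hand, by linear
algebra,
$$\theta = c \, \Pf\left(\frac{\{f_i, f_j\}}{f_if_j}\right)_{i,j \leq 2n} \Omega$$
with a nonzero constant $c$. The Pfaffian has no pole along $E$, so $\Omega$ has one.
\end{proof}

\begin{proposition} \label{prop:K}
A generic component $U$ of $R /\!\!/ G$ satisfies (K).
\end{proposition}

\begin{proof}
The variety $R$ is closed in the vector space $W = \End(\bC^N)^m$. Since $G$ is
reductive, $\cO(U)$ is a quotient of $\bC[W]^G$. Choose homogeneous generators
$f_i$ of the latter algebra, of degrees $d_i > 0$. Left and right invariant vector
fields on $G$ are restrictions of the linear vector fields $X \mapsto X\xi$ and
$X \mapsto \xi X$. Hence $\Pi$ extends to a bivector field on $W$ with homogeneous
quadratic coefficients, and $\Pi(df_i, df_j)$ is homogeneous of degree $d_i+d_j$.
Its projection to $\bC[W]^G$ has the same degree and the same restriction to $G^m$.
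So Lemma \ref{lm:quadratic} applies.
\end{proof}

The relation between $\sigma$ and $K_2$ is familiar from Fock-Goncharov
\cite{Foc-Gon}, and the description of $\sigma$ by a group cocycle goes back to
\cite{Gol} and Karshon \cite{Kar}. We give an argument which covers arbitrary
conjugacy classes.

\begin{proposition} \label{prop:symbol}
The form (\ref{eqn:Goldman}) is of symbol type.
\end{proposition}

\begin{proof}
Fix $\rho_0 \in R$, with boundary monodromies $X_j^0$. The variety of tuples
$(\rho, h_1, \cdots, h_b) \in R \times G^b$ with $X_j = h_jX_j^0h_j^{-1}$ maps onto
$R /\!\!/ G$. Take a closed point of its fiber over the generic point of $U$, and
spread it out. We get a smooth irreducible variety $V$, \'{e}tale over the smooth
locus of $U$, with an algebraic family of tuples $(\rho_v, h_j(v))$. Put
$K = \bC(V)$.

Let $\hat{\Sigma} = \Sigma \cup \Sigma'$ be the double of $\Sigma$. Put the local
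system $\rho_v$ on $\Sigma$ and $\rho_0$ on $\Sigma'$, and glue them along the
$j$-th circle by $h_j(v)$. This gives a homomorphism
$$\hat{\rho}: \pi_1(\hat{\Sigma}) \rightarrow G(\cO(V)) \subset GL(K),$$
where $GL(K)$ is the stable general linear group.

The map $z(A) = dA \, A^{-1}$ is a $1$-cocycle on $GL(K)$ for the adjoint action.
The trace of its cup square is the $2$-cocycle
$$c(A, B) = \tr(A^{-1}dA \wedge dB \, B^{-1}),$$
with values in the trivial module $\Omega^2_{K/\bC}$. So $c$ defines a
homomorphism $H_2(GL(K), \bZ) \rightarrow \Omega^2_{K/\bC}$. Let $\tau$ be its
value on $\hat{\rho}_*[\hat{\Sigma}]$.

For $t \in T_vV$, contracting $z \circ \hat{\rho}$ with $t$ gives the infinitesimal
deformation class $z_t \in H^1(\hat{\Sigma}; \fg_{\hat{\rho}_v})$. Therefore
$$\tau(t, t') = 2 \langle \tr(z_t \cup z_{t'}), [\hat{\Sigma}] \rangle.$$
The family is constant on $\Sigma'$. So $z_t$ lifts to
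$H^1(\hat{\Sigma}, \Sigma'; \fg_{\hat{\rho}_v})
= H^1(\Sigma, \partial\Sigma; \fg_{\rho_v})$, while its restriction to $\Sigma$
is the deformation class of $\rho_v$. By (\ref{eqn:Goldman}), $\tau = 2\sigma$ on $V$.

Since $SL(K)$ is perfect, the Hochschild-Serre spectral sequence gives an exact
sequence
$$H_2(SL(K), \bZ) \rightarrow H_2(GL(K), \bZ) \rightarrow H_2(K^*, \bZ)
= \wedge^2K^*.$$
The first group is $K_2(K)$. It is generated by the Steinberg symbols, which are
the classes of the commuting pairs $\mathrm{diag}(u, u^{-1}, 1)$,
$\mathrm{diag}(u', 1, u'^{-1})$. See Milnor \cite{Mil}, $\S\S 5, 8, 9$. Moreover,
the determinant has a section by diagonal matrices. Hence $H_2(GL(K), \bZ)$ is
generated by the cycles $[A|B] - [B|A]$ with $A = \mathrm{diag}(a_i)$ and
$B = \mathrm{diag}(b_i)$. On such a cycle, $c$ takes the value
$$2 \sum_i \dlog a_i \wedge \dlog b_i.$$
Thus $\tau$, and hence $\sigma$, is of symbol type.
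\end{proof}

Propositions \ref{prop:K} and \ref{prop:symbol} are the hypotheses of Theorem
\ref{thm:main}. We have therefore proved

\begin{theorem} \label{thm:character}
Let $G$ be any connected complex reductive group, and let $U$ be a generic
component, of dimension $2n$, of a $G$-character variety with semisimple boundary
monodromies. Then $U$ has a log symplectic compactification $(Y,D)$, which is a dlt
pair with $K_Y + D \sim 0$. The cohomology of $U$ is Hodge-Tate, and
$$[\sigma]^p: \Gr^W_{2n-2p}H^k(U) \rightarrow \Gr^W_{2n+2p}H^{k+2p}(U)$$
is an isomorphism for all $p, k \geq 0$.
\end{theorem}

\begin{remark}
The theorem concerns the whole cohomology. For the twisted $SL_r$-character
variety, with $r$ arbitrary, it includes the part on which the group of
$r$-torsion local systems acts nontrivially.
\end{remark}

\begin{remark}
The weights of $H^k(U)$ are at least $k$. Taking $p=n$, we see that
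$\Gr^W_{4n}H^j(U)$ is one dimensional for $j = 2n$ and zero otherwise. For smooth
$U$, this says that the dual complex of the boundary has the rational homology of
$S^{2n-1}$. Katzarkov-Noll-Pandit-Simpson \cite{KNPS} predict that it is a homotopy
sphere. For results on $GL_r$, see \cite{Mel} and Su \cite{Su}.
\end{remark}

\section{Comparison with Lam-Speyer's theorem}

Consider an upper cluster algebra over $\bC$ of geometric type, with the frozen
variables inverted, whose extended exchange matrix has full rank. Assume that it
is finitely generated, and that its spectrum $U$ is smooth of dimension $2n$. Each
cluster $(x_1, \cdots, x_{2n})$ defines an open torus in $U$. Let $\sigma$ be a
Gekhtman-Shapiro-Vainshtein form of full rank (\cite{GSV}, \cite{Lam-Spe}). This
is a rational $2$-form which in every cluster has the shape
$$\sigma = \sum_{i<j} c_{ij} \dlog x_i \wedge \dlog x_j,$$
with $(c_{ij})$ a constant invertible skew-symmetric matrix.

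\begin{lemma} \label{lm:cluster}
The form $\sigma$ is regular and nondegenerate on $U$, and (K) holds.
\end{lemma}

\begin{proof}
Let $U^{\circ} \subset U$ be the union of the cluster tori. By the definition of
the upper cluster algebra, $\cO(U^{\circ}) = \cO(U)$. Removing a prime divisor
from a smooth affine variety enlarges its ring of functions. So
$U \setminus U^{\circ}$ has codimension at least two. Since $\sigma$ is regular
and nondegenerate on $U^{\circ}$, the same is true on $U$.

A nonconstant $f \in \cO(U)$ is a nonconstant Laurent polynomial in one cluster.
It has a pole along a boundary divisor of the compactification $(\bP^1)^{2n}$ of
that torus. Along the same divisor, $\Omega$ has a simple pole. This gives (K).
\end{proof}

The form $\sigma$ is visibly of symbol type, so Theorem \ref{thm:main} gives

\begin{theorem} \label{thm:cluster}
For $U$ and $\sigma$ as above, $U$ has a log symplectic compactification,
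$H^*(U)$ is Hodge-Tate, and (\ref{eqn:CHL}) holds.
\end{theorem}

By Muller \cite{Mul}, the hypotheses are satisfied by every locally acyclic cluster
variety of full rank and even dimension. These include the Louise varieties treated
in \cite{Lam-Spe}. The proofs of Lam-Speyer and Mellit cut $U$ into simple pieces,
prove (\ref{eqn:CHL}) on each piece, and reassemble the result by long exact
sequences. Here one torus in $U$, or a quadratic Poisson bracket together with a
class in $K_2$, takes the place of the decomposition. In both settings, the
symmetry comes from the contraction with $\sigma^{-1}$ on the logarithmic Dolbeault
complex of a minimal model.

\end{document}
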